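\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\hs}[1]{\lVert #1\rVert_{\rm HS}}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

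\begin{document}
\title{On P\'olya's conjecture for Neumann eigenvalues in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P15; Secondary 35P20, 47A55}
\keywords{P\'olya's conjecture, Neumann Laplacian, semi-classical constant, perturbation determinant, limiting absorption}

\begin{abstract}
We prove P\'olya's conjecture for the Neumann Laplacian in all sufficiently large dimensions: on an arbitrary open set of finite measure, the number of eigenvalues below any energy exceeds its semi-classical value. The excess is at least a universal multiple of a perimeter defined by the heat kernel. We compare the counting function with a perturbation determinant and show that, up to a small fraction of this perimeter, the determinant scales like the volume. This turns an averaged inequality of Kr\"oger type into an inequality at fixed energy.
\end{abstract}

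\maketitle
\tableofcontents

\section{Introduction}

Bounds on the \emph{number} of eigenvalues rarely hold with the semi-classical constant $L^{\rm cl}_{0,d}=|B_1|/(2\pi)^d$. For the Cwikel--Lieb--Rozenblum (CLR) inequality, Carvalho Corso and Ried \cite{CR24} determined the best constant that the method of \cite{HKRV23} can give. Its ratio to $L^{\rm cl}_{0,d}$ tends to $5.34\ldots$ as $d\to\infty$, although one expects semi-classics to become accurate in this limit. Here we show that in large dimensions nothing at all is lost in one of the oldest problems of this kind.

\begin{definition}[Counting function and heat perimeter]
Let $\Omega\subset\R^d$ be open with $0<|\Omega|<\infty$. For $\lambda>0$, let $N_\Omega(\lambda)$ be the supremum of the dimensions of those subspaces of $H^1(\Omega)$ whose non-zero elements satisfy $\int_\Omega|\nabla u|^2<\lambda\int_\Omega|u|^2$. For $t>0$, let
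\[
P_t(\Omega)\coloneqq\int_{\R^d\setminus\Omega}\ee^{t\Delta}\1_\Omega\dd x>0 .
\]
\end{definition}

If the Neumann Laplacian on $\Omega$ has discrete spectrum, then $N_\Omega(\lambda)$ is the number of its eigenvalues below $\lambda$. The Neumann half of P\'olya's conjecture \cite{Pol54,Pol61} is the inequality
\begin{equation}\label{eq:polya}
N_\Omega(\lambda)\ge L^{\rm cl}_{0,d}\,|\Omega|\,\lambda^{d/2}\qquad\text{for all $\Omega$ and all $\lambda>0$.}
\end{equation}

\subsection{Main result}

\begin{theorem}[P\'olya's inequality in high dimensions]\label{thm:main}
There are absolute constants $d_0$ and $c_0>0$ such that for all $d\ge d_0$, all open sets $\Omega\subset\R^d$ with $0<|\Omega|<\infty$, and all $\lambda>0$,
\begin{equation}\label{eq:main}
N_\Omega(\lambda)\ge L^{\rm cl}_{0,d}\,\lambda^{d/2}\bigl(|\Omega|+c_0\,P_{d/(2\lambda)}(\Omega)\bigr).
\end{equation}
\end{theorem}

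Choosing $\lambda$ so that the right-hand side of \eqref{eq:polya} equals $k$, we obtain the following.

\begin{corollary}[Individual eigenvalues]
For $d\ge d_0$, the min-max values $0=\lambda_1^{\rm N}\le\lambda_2^{\rm N}\le\dots$ of the Neumann Laplacian on $\Omega$ satisfy
\[
\lambda^{\rm N}_{k+1}<4\pi^2\Bigl(\frac{k}{|B_1|\,|\Omega|}\Bigr)^{2/d}\qquad\text{for all }k\ge1 .
\]
\end{corollary}

\begin{remark}
For smooth bounded sets, $P_t(\Omega)\sim\sqrt{t/\pi}\,|\partial\Omega|$ as $t\downarrow0$. Hence the last term in \eqref{eq:main} has the size of the second Weyl term, uniformly in $d$. The value of $d_0$ given by our proof is very large, and we have not computed it. The proof does not cover low dimensions, and we make no claim about the CLR constant itself.
\end{remark}

\subsection{Comparison with previous results}

To our knowledge, \eqref{eq:polya} was not known in any dimension $d\ge2$. P\'olya \cite{Pol61} and Kellner \cite{Kel66} proved it for tiling domains. For general domains it holds for the first two non-trivial eigenvalues \cite{Wei56,BH19}. Kr\"oger \cite{Kro92} proved it after integration in $\lambda$, which gives \eqref{eq:polya} with an extra factor $2/(d+2)$; the Dirichlet counterpart is due to Berezin \cite{Ber72} and Li--Yau \cite{LY83}. The inequality is now also known for the disk \cite{FLPS23}, for balls \cite{FLPS26,Li26a}, and for annuli and spherical shells \cite{DS26,Li26b}. We refer to \cite{Fil25,FL26} for convex sets and to \cite{HJLW26} for further estimates towards \eqref{eq:polya}. On the Dirichlet side, Tang and Wang \cite{TW26} recently settled the case of bounded simply connected planar domains.

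Two difficulties are specific to arbitrary sets. First, bracketing controls the remainder in Weyl's law only by the perimeter times a logarithm \cite{NS05,JL25}, whereas we can afford no more than a small fraction of the perimeter. Second, in units adapted to the Weyl term, a microscopic hole in $\Omega$ scatters waves with a strength of order $d$ times its volume. One has to exclude that many such holes act coherently.

\subsection{Outline of the proof}

We first split off the part of $\Omega$ with small local density, where a trace argument gives more eigenvalues than needed. On the rest we use band-limited trial functions and add a small positive term, which opens a spectral gap outside $\Omega$. If its coupling constant is made complex, the number of negative eigenvalues becomes the boundary value of the phase of a perturbation determinant. The proof then has three steps.

\begin{enumerate}[label=(\roman*)]
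\item \emph{The determinant scales like the volume} (Theorem~\ref{thm:scaling}). In high dimensions, a reflection hardly changes a given component of the momentum. We may therefore damp all momenta outside a half-space. For such one-sided resolvents, a differential inequality in the style of Mourre \cite{Mou81} moves the energy off the real axis without logarithmic loss. There a commutator identity, akin to the sum rules of Harrell and Stubbe \cite{HS97}, gives the scaling law.

\item \emph{Microscopic structure does not matter} (Theorem~\ref{thm:rough}). Scattering between transversal directions obeys a bilinear estimate, and we reduce to this case by a Whitney decomposition, as in \cite{TVV98}. Backscattering is not transversal. It is controlled by the smallness of spherical caps, much as in Falconer's theorem on distance sets \cite{Fal85}.

\item \emph{An averaged inequality with a surplus} (Proposition~\ref{prop:average}). We refine Kr\"oger's plane wave argument to gain a multiple of the perimeter on average over an interval of energies. By (i) and (ii), the gain is present at each energy.
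\end{enumerate}

\subsection{Overview of the article}

Section~\ref{sec:operators} introduces the comparison operators and states Theorems~\ref{thm:scaling} and~\ref{thm:rough}. Section~\ref{sec:resolvent} contains the resolvent estimates, from which we derive these two theorems in Sections~\ref{sec:scaling} and~\ref{sec:rough}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Two decomposition lemmas are proved in Appendix~\ref{sec:app}.

\section{The comparison operators}\label{sec:operators}

In this section we fix the units and define the operators whose determinants we study. Throughout, $d$ is large, and $C,c$ are positive absolute constants that may change from line to line.

\subsection{Normalization}

By scaling we may take $\lambda=d/2$. We write $p$ for $-\ii\nabla$ and for the Fourier variable, and set
\[
s\coloneqq|p|^2-d/2,\qquad \Pi\coloneqq\1_{\{s<0\}},\qquad \nu\coloneqq L^{\rm cl}_{0,d}(d/2)^{d/2}.
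\]
\emph{All integrals and norms in $x$ are taken with respect to $\nu\dd x$.} Let $\varpi$ be Lebesgue measure in $p$, normalized by $\varpi\{s<0\}=1$. For $f\in L^2$, let $\mu_f$ be the multiple of $|\widehat f(q)|^2\dd q$ with mass $\norm f_2^2$. Then $\Tr f(x)g(p)=\int f\int g\dd\varpi$ and
\begin{equation}\label{eq:HS}
\hs{g(p)f(x)g'(p)}^2=\iint|g(p+q)|^2|g'(p)|^2\dd\varpi(p)\dd\mu_f(q).
\end{equation}
For $[g,f]g'$ one replaces $g(p+q)$ by $g(p+q)-g(p)$. Under $\varpi$, the variable $s$ has density at most $\ee^{s+1}$. Considering the midpoint $p+q/2$, we also find
\begin{equation}\label{eq:lens}
\varpi\{s<t\}=(1+2t/d)_+^{d/2},\qquad \varpi\{p: s(p)<t,\ s(p+q)<t\}\le \ee^{t-|q|^2/4}.
\end{equation}
The letter $e$ always denotes a unit vector. On a sphere of radius at most $\sqrt d$, the set $\{|p\cdot e|>y\}$ has relative measure at most $2\ee^{-y^2/2}$. In particular, all moments of $p\cdot e$ are bounded independently of $d$.

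We put $\cE(f)\coloneqq\int\min(|q|^2,1)\dd\mu_f$, where an additive constant in $f$ is ignored. Note that $\cE(f)$ is comparable to $\mathbb E\norm{f-f(\cdot+y)}_2^2$, where $y$ is a standard Gaussian vector. The next lemma uses the subadditivity argument of \cite{KKO18}.

\begin{lemma}[Fourier tails of sets]\label{lem:tails}
Let $\chi$ be the indicator function of a set of finite measure. For $0<\tau\le2$ and $q_0\ge1$,
\[
\int\min(|q|^2/\tau^2,1)\dd\mu_\chi\le C\tau^{-1}\cE(\chi),\qquad \mu_\chi\{|q|\ge q_0\}\ge c\,q_0^{-2}\,\cE(\chi).
\]
\end{lemma}

\begin{proof}
Let $F(t)=\int(1-\ee^{-t^2|q|^2/2})\dd\mu_\chi=\frac12\mathbb E\norm{\chi-\chi(\cdot+ty)}_1$. By the triangle inequality, $F(nt)\le nF(t)$ for $n\in\mathbb N$. This gives the first bound. It also gives $F(1)/n\le F(1/n)\le q_0^2n^{-2}\cE(\chi)+\mu_\chi\{|q|\ge q_0\}$, and we take $n\approx Cq_0^2$.
\end{proof}

\subsection{Cut-off functions}

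Fix $R\ge1$ with $\ee^{3R+1}\le d$, and let $M\coloneqq\lceil\log^2d\rceil$. Our estimates involve a parameter $\Lambda\ge M+\ee^{3R+1}$, and
\[
X\lesssim Y\quad\text{means}\quad X\le\Lambda^CY .
\]
Let $a=a(s)$ be a standard smooth cut-off with values in $[0,1]$, equal to $1$ for $s\le3R$ and to $0$ for $s\ge3R+1$. Set $h\coloneqq a^2s+1-a$. We call a closed set $Z\subset\R^d$ \emph{$e$-directed} if $\Lambda^{-1}\le p\cdot e\le\Lambda$ on $Z$.

We use two partitions of unity, the \emph{short} one with $M'=M$ and the \emph{full} one with $M'=d$. Take standard smooth cut-offs on $\R$ with $\alpha_+^2+\alpha_-^2+\alpha_0^2=\beta_0^2+\beta_1^2=1$. Here $y\mapsto\alpha_\pm(\pm y)$ is supported in $[\frac18,M']$ and equals $1$ on $[\frac14,M'/2]$, while $\beta_1$ vanishes below $-2M'$ and equals $1$ above $-M'$. For $1\le j\le M'$ put
\[
\psi_{\pm j}\coloneqq\beta_1(s)\alpha_\pm(p_j)\prod_{i<j}\alpha_0(p_i),\qquad
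\psi_0\coloneqq\Bigl(\beta_0(s),\ \beta_1(s)\prod_{i\le M'}\alpha_0(p_i)\Bigr).
\]
Then $\sum_j|\psi_j|^2=1$, and $\supp\psi_{\pm j}$ is $(\pm e_j)$-directed once $\Lambda\ge M'$. The remainder satisfies
\begin{equation}\label{eq:remainder}
|h|\ge1\ \text{on }\supp\psi_0\quad\text{(full)},\qquad
\varpi(\supp\psi_0\cap\supp a)\le \ee^{-cM}\quad\text{(short)}.
\end{equation}
In the first case, either all $|p_j|\le\frac14$ or $|p|\ge d/2$. In the second, the set $\{s\le-M\}$ has measure at most $\ee^{-M}$. On the other spheres we write $p=|p|y/|y|$ with Gaussian $y$; with probability at least $1-\ee^{-cM}$ we have $0.6\le|p|/|y|\le0.8$ and $1\le|y_j|\le2$ for some $j\le M$.

A third family of cut-offs is provided by the following lemma, proved in Appendix~\ref{sec:app}. We write $|p\wedge p'|^2=|p|^2|p'|^2-(p\cdot p')^2$.

\begin{lemma}[Transversal expansion]\label{lem:whitney}
Let $n\in\mathbb N$ and let $d$ be large, depending on $n$. There is a countable expansion
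\[
|p\wedge p'|^{2n}=\sum_\iota c_\iota\,\varphi_\iota(p)\,\varphi'_\iota(p')\qquad(|p|,|p'|\le d)
\]
and there are numbers $k_\iota\ge1$ with the following properties, in which $C$ does not depend on $n$.
\begin{enumerate}[label=(\roman*)]
\item $|c_\iota|\le d^{Cn}k_\iota^{-2n}$ and $\sum_\iota k_\iota^{-C}\le d^{Cn}$.
\item The functions $\varphi_\iota,\varphi'_\iota$ are smooth, real and bounded by $1$. Their first and second derivatives are bounded by $(dk_\iota)^C$.
\item If $\Lambda\ge(dk_\iota)^C$, there are $e_+,e_-$ such that, for both signs, $\supp\varphi_\iota$ is $e_\pm$-directed and $\supp\varphi'_\iota$ is $(\pm e_\pm)$-directed.
\end{enumerate}
\end{lemma}

The integer $n$ is an absolute constant, fixed in Section~\ref{sec:rough}. Another integer $N\ge2n+3$, independent of $d$, is fixed in Section~\ref{sec:proof}; the constants $C$ do not depend on it. With $\hat p=p/|p|$, define the tensor-valued functions
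\begin{equation}\label{eq:letters}
\ell_{i,l,j}\coloneqq\bigl(|p|-\sqrt{d/2}\bigr)^i\,|p|^l\,\bigl(2^{-1/2}(1,\hat p)\bigr)^{\otimes j}\qquad(0\le i\le2N,\ 3\le l\le N,\ j\ge0).
\end{equation}
We now construct a symbol that absorbs multiplication by all of these functions.

\begin{lemma}[The symbol $b$]\label{lem:b}
There is a function $b$ on $\R^d$ with values in a Hilbert space, supported in $\supp a$ and having $a$ and $as$ among its components, such that
\begin{equation}\label{eq:b}
|b|\le C\inner s,\qquad|\partial_eb|\lesssim\inner{p\cdot e},\qquad|\partial_e\partial_{e'}b|\lesssim\inner{p\cdot e}\inner{p\cdot e'},
\end{equation}
and such that for every bounded function $m(x)\ge0$ the operator $B=\sqrt m\,b(p)$ satisfies
\begin{equation}\label{eq:dom}
\norm{B\,\ell(p)u}\le\Lambda_\ell\norm{Bu}.
\end{equation}
Here $\Lambda_\ell=(M+R)^C$ or $\Lambda_\ell=d^C$ if $\ell=\psi_{\pm j}$ belongs to the short or the full partition, $\Lambda_\ell=(d^Nk_\iota)^C$ if $\ell\in\{\varphi_\iota,\varphi'_\iota\}$, and $\Lambda_\ell=(d^N(1+j))^C$ if $\ell=\ell_{i,l,j}$. The exponent $C$ does not depend on $n$.
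\end{lemma}

\begin{proof}
Let $\mathbf l$ be the direct sum of all the functions $\ell/\Lambda_\ell$. The short partition functions vanish for $s\le-2M$. Hence, if $C$ is large, we have on $\supp a$
\[
|\mathbf l|\le\tfrac12,\qquad\inner s|\partial_e\mathbf l|\le\inner{p\cdot e},\qquad\inner s|\partial_e\partial_{e'}\mathbf l|\le\inner{p\cdot e}\inner{p\cdot e'}.
\]
Set $b=(a,as)\otimes\bigoplus_{k\ge0}\mathbf l^{\otimes k}$. Then \eqref{eq:b} holds. The components of $b\otimes\ell/\Lambda_\ell$ are among those of $b$, which gives \eqref{eq:dom}.
\end{proof}

\subsection{The determinant}

For real functions $w,U,m$ and $z\in\mathbb C$ we set
\begin{equation}\label{eq:H}
Q[w,U]\coloneqq\tfrac12(sw+ws)+U,\qquad H\coloneqq a\,Q[w,U]\,a+(1-a)+z\,b^*m\,b .
\end{equation}
Equivalently, $H=h+b^*Vb$ with $V=(1-w)\mathsf E_1+U\mathsf E_2+zm$, where $\mathsf E_1,\mathsf E_2$ are constant self-adjoint contractions acting on the components $a$ and $as$. The subscript $\infty$ refers to $(w,U,m)=(0,0,1)$. Thus $H_\infty=1-a+z|b|^2$.

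\begin{definition}[Admissible data]
Let $P>0$. The data $(w,U,m;z)$ are \emph{$\Lambda$-admissible} if $|z|\le1$, $\re z>0$, $\im z\le-1/\Lambda$, and for the indicator function $\chi$ of some set of finite measure
\[
|1-w|+|U|\le\Lambda m\le\Lambda^2,\qquad \cE(\chi)+\norm{w-\chi}_1+\norm U_1+\norm{m-(1-\chi)}_1\le\Lambda P .
\]
\end{definition}

In this case $H-H_\infty$ is trace class and $H_\infty$ is invertible. So is $H$, since $Hu=0$ implies $Bu=0$ and then $hu=0$. We define
\[
\Phi\coloneqq\lim_{\varepsilon\downarrow0}\log\det\bigl((H-\ii\varepsilon)(H_\infty-\ii\varepsilon)^{-1}\bigr),
\]
with the branch of the logarithm that vanishes as $\varepsilon\to\infty$. We write $H_r$ and $\Phi_r$ if $w,U,m$ are replaced by $w(\cdot/r),U(\cdot/r),m(\cdot/r)$. Up to unitary equivalence, this is the same as replacing $p$ by $p/r$ in all symbols. We always assume $1-2R/d\le r^2\le1$. Then $r^{-d}\lesssim1$, and the dilated data are $2\Lambda$-admissible.

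\begin{theorem}[Scaling law]\label{thm:scaling}
Let the data be $\Lambda$-admissible. Assume that $\norm{\nabla f}_1\le\Lambda P$ and $\norm{\nabla_jf}_1\le\Lambda P/\sqrt d$ for $f\in\{w,U,m\}$ and $j\le M$. Then
\[
|r^{-d}\Phi_r-\Phi_1|\lesssim d^{-c}P .
\]
\end{theorem}

The derivative of $\Phi$ under an integrable change $\dot V$ of $V$ is $\Tr(b^*\dot Vb\,H^{-1})$. Our second estimate bounds it.

\begin{theorem}[Rough potentials]\label{thm:rough}
Let the data be $\Lambda$-admissible.
\begin{enumerate}[label=(\alph*)]
\item For every constant contraction $\mathsf E$, we have $|\Tr(b^*f\mathsf Eb\,H^{-1})|\lesssim d^C\norm f_1$.
\item If $|f|\le\Lambda m$, $\norm f_1\le\Lambda P$ and $\norm{\ee^{\Delta/8}f}_2^2\le\xi P$ with $\xi\le1$, then for $i=1,2$
\[
|\Tr(b^*(\Delta^Nf)\mathsf E_ib\,H^{-1})|\lesssim\bigl(d^{C-N}+d^{CN}\xi^{1/20}\bigr)P .
\]
\end{enumerate}
\end{theorem}

\section{Resolvent estimates}\label{sec:resolvent}

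In this section we bound resolvents uniformly up to the real axis. We fix $\Lambda$-admissible data and $0<\theta,\varepsilon\le1$, and put
\[
L\coloneqq h+\theta\,b^*Vb-\ii\varepsilon,\qquad G\coloneqq L^{-1},\qquad B\coloneqq\sqrt m\,b .
\]
With $\Gamma=-\im L\ge\theta B^*B/\Lambda$ we have $\im G=G^*\Gamma G=G\Gamma G^*$ and $\norm{\Gamma^{1/2}G\Gamma^{1/2}}\le1$. Let $\norm u_G^2\coloneqq\inner{u,(1+\im G)u}$, and $\norm Y_G^2\coloneqq\Tr Y^*(1+\im G)Y$ for Hilbert--Schmidt operators $Y$. Then
\begin{equation}\label{eq:absorb}
\norm{BGu}+\norm{BG^*u}\lesssim\theta^{-1/2}\norm u_G,\qquad\norm{BGB^*}\lesssim\theta^{-1}.
\end{equation}
The same holds if further damping is added to $L$, and, with the same $B$, for $G_\infty$.

We extend $\partial_e$ to operators as the generator of conjugation by $\ee^{\ii te\cdot x}$. It differentiates symbols in the direction $e$ and annihilates functions of $x$. Since the trace is invariant under conjugation, the trace of a derivative vanishes. We write
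\[
\norm Y_*\coloneqq\hs Y+\sup_e\hs{\partial_eY},\qquad[Y]\coloneqq\bigl(\hs Y\norm Y_*\bigr)^{1/2}.
\]

\subsection{One-sided resolvents}

Let $Z$ be $e$-directed and let $\gamma(p)=\min(\operatorname{dist}(p,Z),d)$. Let $v$ be a smooth function of $p\cdot e$ with values in $[\Lambda^{-1},3\Lambda]$ and first two derivatives $\lesssim1$, such that $v=2p\cdot e$ on $Z$. For $0\le\eta\le1$ define
\[
G_\eta\coloneqq(L-\ii\gamma^2-\ii\eta v)^{-1},\qquad G^Z\coloneqq G_0,\qquad\cD\coloneqq\partial_\eta+\ii\partial_e .
\]

\begin{lemma}[Differential inequality]\label{lem:mourre}
We have $\norm{G_\eta}\lesssim\eta^{-1}$ and
\begin{equation}\label{eq:mourre}
\norm{G_\eta u}+\norm{G_\eta^*u}\lesssim\eta^{-1/2}\norm u_{G_\eta},\qquad
|\inner{u,(\cD G_\eta)u'}|\lesssim\eta^{-1/2}\norm u_{G_\eta}\norm{u'}_{G_\eta}.
\end{equation}
For Hilbert--Schmidt operators $X,Y$, which may depend on $\eta$,
\begin{equation}\label{eq:trace-der}
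\Bigl|\frac{\mathrm d}{\mathrm d\eta}\Tr XG_\eta Y\Bigr|\lesssim\eta^{-1/2}\Bigl(\norm{X^*}_{G_\eta}\norm Y_{G_\eta}+\hs{\cD X}\norm Y_{G_\eta}+\norm{X^*}_{G_\eta}\hs{\cD Y}\Bigr).
\end{equation}
Moreover, if $|\psi|+|\partial_e\psi|\lesssim1$, then
\begin{equation}\label{eq:apriori}
\norm{\psi(p)Y}_{G_\eta}\lesssim[Y].
\end{equation}
\end{lemma}

\begin{proof}
Put $\phi=G_\eta^*u$ and $\phi'=G_\eta u'$. The formula for $\im G_\eta$ gives
\[
\theta^{1/2}\norm{B\phi}+\norm{\gamma\phi}+(\eta+\varepsilon)^{1/2}\norm\phi\lesssim\norm u_{G_\eta},
\]
and likewise for $\phi'$. This proves the first part of \eqref{eq:mourre}. Next, $\inner{u,(\cD G_\eta)u'}=-\inner{\phi,E\phi'}$, where
\[
E=\ii(\partial_eh-v)+\ii\theta(\partial_eb^*Vb+b^*V\partial_eb)+2\gamma\,\partial_e\gamma+\eta\,\partial_ev .
\]
Since $|\partial_eb|\lesssim1+\gamma$ and $|\partial_e\gamma|\le1$, all terms except the first obey the claimed bound. We write $\partial_eh-v=\alpha h+\beta$, where $|\beta|\lesssim\gamma$ and $\alpha$ is supported in $\{s>3R,\ \gamma<1\}$ with $|\alpha|\lesssim1$. This is possible because $\partial_eh=2p\cdot e$ for $s\le3R$, and $h\ge c$ otherwise. The equation for $\phi'$ shows that $\norm{\alpha h\phi'}\lesssim\norm{u'}_{G_\eta}$. This proves \eqref{eq:mourre}.

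The derivative in \eqref{eq:trace-der} equals $\Tr\cD(XG_\eta Y)$, so \eqref{eq:trace-der} follows from the product rule. For fixed $Y$ it implies that $F(\eta)=\norm{\psi Y}_{G_\eta}$ satisfies $|F'|\lesssim\eta^{-1/2}(F+\norm Y_*)$. Also $F(\eta)\lesssim\eta^{-1/2}\hs Y$. By Gronwall's inequality,
\[
F\lesssim\eta_1^{-1/2}\hs Y+\eta_1^{1/2}\norm Y_*\qquad\text{for every }\eta_1\le\Lambda^{-C}.
\]
The choice $\eta_1=\Lambda^{-C}\hs Y/\norm Y_*$ gives \eqref{eq:apriori}.
\end{proof}

\subsection{The full resolvent}

If $\psi$ is supported in $Z$, then $\gamma\psi=0$, and hence
\begin{equation}\label{eq:parametrix}
\psi G=G^Z\psi+G^Z[L,\psi]G,\qquad G\psi=\psi G^Z-G[L,\psi]G^Z .
\end{equation}
If $\psi$ is one of the scalar functions in Lemma~\ref{lem:b} and $\Lambda_\psi\lesssim1$, then \eqref{eq:dom} gives
\begin{equation}\label{eq:comm}
|\inner{u,[L,\psi]u'}|\lesssim\theta\norm{Bu}\norm{Bu'} .
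\end{equation}

\begin{lemma}[A priori bounds]\label{lem:full}
For such $\psi$ we have $\norm{\psi u}_G\lesssim\norm u_{G^Z}$. Moreover,
\begin{equation}\label{eq:crude}
\norm Y_G\lesssim d^C[Y],\qquad|\Tr XGY|\lesssim d^C\norm X_*\norm Y_* ,
\end{equation}
and, with the remainder $\psi_0$ of the short partition,
\begin{equation}\label{eq:fine}
\norm Y_G\lesssim[Y]+d^C\norm{|\psi_0|^2Y}_* .
\end{equation}
\end{lemma}

\begin{proof}
For the first claim, apply $\Gamma^{1/2}$ to the second identity in \eqref{eq:parametrix} and use \eqref{eq:dom}, \eqref{eq:absorb} and \eqref{eq:comm}. Together with \eqref{eq:apriori}, it gives $\norm{\psi_j^2Y}_G\lesssim[Y]$ for $j\ne0$. For the full partition, $\Lambda$ has to be replaced by $d\Lambda$ here. Its remainder is handled by \eqref{eq:remainder} and the identities $hG=1-(L-h)G$ and $Gh=1-G(L-h)$, which yield
\begin{equation}\label{eq:elliptic}
\norm{|\psi_0|^2Gu}\lesssim d^C\norm u_G,\qquad\norm{|\psi_0|^2u}_G\lesssim d^C\norm u\qquad\text{(full partition)}.
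\end{equation}
Summing over the full partition proves the first bound in \eqref{eq:crude}. Summing over the short one then proves \eqref{eq:fine}.

For the trace, insert the full partition and use
\begin{equation}\label{eq:localize}
\Tr X\psi_j^2GY=\Tr X\psi_jG^Z\psi_jY+\Tr X\psi_jG^Z[L,\psi_j]GY,\qquad Z=\supp\psi_j .
\end{equation}
The first term is bounded by integrating \eqref{eq:trace-der} over $0<\eta<1$. The second is bounded by \eqref{eq:comm} and \eqref{eq:absorb}, and the remainder by \eqref{eq:elliptic}.
\end{proof}

\section{The scaling law}\label{sec:scaling}

In this section we prove Theorem~\ref{thm:scaling}. We first show that the determinant is insensitive to $\varepsilon$ once its volume term is subtracted. We then prove the scaling law for $\varepsilon$ not too small.

\subsection{Subtracting the volume term}

Write $W\coloneqq V_\infty-V=\chi V_\infty+W_1$. Then $W_1$ is a sum of three terms, each a constant operator times a function $f$ with $\norm f_\infty\lesssim1$ and $\norm f_1\lesssim P$. Let $F\coloneqq V/\sqrt m$, with $F=0$ where $m=0$, and
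\[
g\coloneqq\theta\,b\,G_\infty b^*,\qquad X\coloneqq FgWb,\qquad Y\coloneqq b^*Wg\sqrt m .
\]
The resolvent identity gives
\begin{equation}\label{eq:XY}
XG=Fb\,(G-G_\infty),\qquad GY=(G-G_\infty)B^* .
\end{equation}
Define
\[
\Psi(\theta,\varepsilon)\coloneqq\log\det(LG_\infty)-\norm\chi_1\int\log\bigl((h-\ii\varepsilon)G_\infty\bigr)\dd\varpi .
\]
Then $\Psi(0,\varepsilon)=0$. Using the resolvent identity twice, we find
\begin{equation}\label{eq:dPsi}
\theta\,\partial_\theta\Psi=-\Tr W_1g+\Tr VgWg+\theta\Tr XGY .
\end{equation}

To estimate these terms we use the weights $\omega_e\coloneqq(\inner s\inner{p\cdot e})^C$. For $0<\tau\le2$, let $\cS(\tau)$ be the class of symbols $k$ supported in $\{s\le3R+1\}$ such that, for some $e_0$ and all $e$,
\[
|k|\lesssim\frac{\tau\,\omega_{e_0}}{|s|+\tau},\qquad|\partial_ek|\lesssim\frac{\omega_{e_0}\omega_e}{|s|+\tau}.
\]
Operator-valued symbols are measured in the Hilbert--Schmidt norm. We call a quantity \emph{negligible} if it is $\lesssim d^C\theta^{-C}\ee^{-cM}P$.

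\begin{lemma}[Perimeter bounds]\label{lem:legs}
Let $k\in\cS(\tau)$ with $\tau\ge\theta$, and let $|k'|\lesssim\omega_{e_0}\1_{\{s\le3R+1\}}$. Then
\[
\hs{[k,\chi]}^2+\hs{\sqrt m\,kWk'}^2\lesssim P .
\]
If $k'$ is supported in $\supp\psi_0$ for the short partition, the second term is negligible. If $k$ is supported there, the first one is. For $k\in\cS(1)$ and any $f$, we have $\hs{[k,f]}^2\lesssim\cE(f)$.
\end{lemma}

\begin{proof}
Let $I(q)=\int|k(p+q)-k(p)|^2(1+|k'(p)|^2)\dd\varpi$. By Cauchy--Schwarz, $I\lesssim1$. If $q=|q|e$ with $|q|\le1$, then $|k'(p)|\lesssim(\omega_{e_0}\omega_e)(p+tq)$ for $0\le t\le1$. Integrating first over spheres and then over $s$, we obtain $I(q)\lesssim\min(|q|^2/\tau,\tau)$ for such $q$. This proves the last claim. By Lemma~\ref{lem:tails}, it also gives $\int I\dd\mu_\chi\lesssim P$. Now write
\[
kWk'=\chi\,kV_\infty k'+[k,\chi]V_\infty k'+kW_1k'
\]
and use $\norm{m\chi}_1\lesssim P$ and \eqref{eq:HS}. The claims involving $\psi_0$ follow by applying Cauchy--Schwarz and \eqref{eq:remainder} in the same integrals.
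\end{proof}

Let $\psi=\psi_j$ with $j\ne0$, and let $Z,e,v$ be associated with its support. Define $g_\eta,X_\eta,Y_\eta$ by replacing $G_\infty$ with $(L_\infty-\ii\eta v)^{-1}$, and put $\tau=\theta+\eta$. Since $\im V_\infty\le-1/\Lambda$, we have $|L_\infty-\ii\eta v|\gtrsim|s|+\tau$ on $\supp a$. By \eqref{eq:b},
\begin{equation}\label{eq:g}
g_\eta\in\tfrac\theta\tau\cS(\tau),\qquad\partial_{e'}g_\eta,\ \partial_\varepsilon g_\eta\in\tfrac\theta{\tau^2}\cS(\tau),\qquad
\cD g_\eta\in\cS(\tau)+\tfrac{2p\cdot e-v}\tau\,\cS(\tau).
\end{equation}
Therefore
\begin{equation}\label{eq:X}
\begin{gathered}
\hs{X_\eta}\lesssim\tfrac\theta\tau\sqrt P,\qquad\norm{X_\eta}_*+\hs{\partial_\varepsilon X_\eta}\lesssim\tfrac\theta{\tau^2}\sqrt P,\\
[X_\eta]+\hs{\cD(X_\eta\psi)}\lesssim\sqrt{P/\theta},
\end{gathered}
\end{equation}
and the same bounds hold for $Y_\eta$ and $\psi Y_\eta$. All of this follows from Lemma~\ref{lem:legs}, except for the contribution of the last term in \eqref{eq:g}. For that term we use \eqref{eq:HS}. If $p\in Z$, then $|b(p)|\lesssim1$, and the factor $2p\cdot e-v$, evaluated at $p+q$, is $\lesssim\min(|q|,1)\,\omega_e(p+q)$. The squared Hilbert--Schmidt norm is thus $\lesssim\tau^{-1}(\cE(w)+\cE(U)+\cE(m))\lesssim P/\theta$.

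\subsection{Moving off the real axis}

\begin{proposition}[Insensitivity to damping]\label{prop:damping}
Under the assumptions of Theorem~\ref{thm:scaling},
\[
|\Psi(1,\varepsilon)-\Psi(1,0+)|\lesssim(\varepsilon^c+d^{-c})P\qquad\text{for }0<\varepsilon\le1 .
\]
\end{proposition}

\begin{proof}
We estimate \eqref{eq:dPsi} twice: with the short partition for $\theta\ge d^{-C_*}$, and with the full partition for smaller $\theta$. Here $C_*$ is an absolute constant chosen in Step 4. In the first case, negligible terms are smaller than any power of $1/d$ times $\Lambda^CP$, and we omit them. In the second case, $\Lambda$ is replaced by $d\Lambda$ in Steps 1--3. Let $\delta=d^{-1/8}$ in the first case and $\delta=1$ in the second.

\emph{Step 1: The localization error.} We have
\[
[L,\psi]=\theta(B^*J+J'Fb),\qquad J=[F,\psi]b,\qquad J'=b^*[\sqrt m,\psi].
\]
Let $f$ be one of $\sqrt m$, $(1-w)/\sqrt m$, $U/\sqrt m$. Because $|1-w|+|U|\le\Lambda m$,
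\[
|f(x)-f(y)|^2\lesssim|w(x)-w(y)|+|U(x)-U(y)|+|m(x)-m(y)| .
\]
We average over Gaussian translations, either in $\R^d$ or along the $j$th axis. This gives $\cE(f)\lesssim P$ and $\int\min(q_j^2,1)\dd\mu_f\lesssim P/\sqrt d$ for $j\le M$. By \eqref{eq:HS}, $\norm J_*\lesssim\sqrt P$. For the short partition, $\psi$ is $\beta_1(s)$ times a Lipschitz function of $p_1,\dots,p_M$, and $\beta_1(s)=1$ outside a set of measure $\ee^{-M}$. Hence $\hs J^2\lesssim P/\sqrt d$ in that case, and $\norm{J|\psi_0|^2}_*^2$ is negligible. In both cases $[J]\lesssim\delta\sqrt P$, and likewise $[J']\lesssim\delta\sqrt P$.

By \eqref{eq:XY}, \eqref{eq:absorb} and Lemma~\ref{lem:full}, applied to $G$ and to $G_\infty$, we get $\hs{JGY}\lesssim\delta\sqrt{P/\theta}$. Similarly, the identity
\[
X\psi G^ZJ'=Fb\,(G-G_\infty)\bigl(\psi J'+[L,\psi]G^ZJ'\bigr)
\]
and \eqref{eq:comm} give $\hs{X\psi G^ZJ'}\lesssim\delta\sqrt{P/\theta}$. Finally, \eqref{eq:X} gives $\hs{X\psi G^ZB^*}+\hs{FbGY}\lesssim\sqrt P/\theta$. Altogether,
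\[
|\Tr X\psi G^Z[L,\psi]GY|\lesssim\delta\,\theta^{-1/2}P .
\]
The term $\Tr X|\psi_0|^2GY$ is negligible for the short partition, by \eqref{eq:crude}. For the full partition it is $\lesssim\theta^{-1/2}P$, by \eqref{eq:elliptic}. Put $T_j(\eta)\coloneqq\theta\Tr X_\eta\psi_jG_\eta\psi_jY_\eta$. Then \eqref{eq:localize} yields
\begin{equation}\label{eq:step1}
\Bigl|\theta\Tr XGY-\sum_{j\ne0}T_j(0)\Bigr|\lesssim\delta\,\theta^{1/2}P .
\end{equation}

\emph{Step 2: The one-sided terms.} Lemma~\ref{lem:mourre} and \eqref{eq:X} give
\begin{equation}\label{eq:step2}
|T_j(\eta)-T_j(0)|\lesssim\eta^{1/2}P,\qquad|T_j(\eta)|\lesssim(\theta/\eta)^3P,\qquad|\partial_\varepsilon T_j(\eta)|\lesssim\eta^{-2}P .
\end{equation}
Taking $\eta=\theta^{1/2}$, we find $|T_j(0)|\lesssim\theta^{1/4}P$.

\emph{Step 3: The first two terms of \eqref{eq:dPsi}.} We have $\int|g|\dd\varpi\lesssim\theta^{1/2}$ and $\int|g|^2\dd\varpi\lesssim\theta$. So all terms containing $W_1$ are $\lesssim\theta^{1/2}P$. With $k=V_\infty g$, what remains is
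\[
\Tr(1-\chi)k\chi k=\iint\operatorname{tr}k(p)\bigl(k(p)-k(p+q)\bigr)\dd\varpi\dd\mu_\chi .
\]
Since $1-\sum_j\psi_j(p)\cdot\psi_j(p+q)=\frac12\sum_j|\psi_j(p)-\psi_j(p+q)|^2$, this differs by $\lesssim\theta P$ from the sum over $j$ of the same expression with $\psi_jk$ in place of $k$. For $j=0$ that expression is negligible (short partition) or $\lesssim\theta^2P$ (full partition, where $\psi_0k\in\theta\cS(1)$).

For $j\ne0$ it is the value at $\eta=0$ of $\Tr K_1K_2$, where $K_1=(1-\chi)\psi_jV_\infty g_\eta\chi$ and $K_2=\chi\psi_jV_\infty g_\eta(1-\chi)$. By \eqref{eq:g} and Lemma~\ref{lem:legs}, $\hs{K_i}\lesssim\theta\sqrt P/\tau$ and $\hs{\cD K_i}\lesssim\sqrt P$. The value at $\eta=0$ is therefore $\lesssim(\eta+\theta^2/\eta^2)P$ for every $\eta$, and hence $\lesssim\theta^{1/2}P$. The same lemma shows that the $\varepsilon$-derivative of the first two terms of \eqref{eq:dPsi} is $\lesssim P/\theta$.

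\emph{Step 4: Conclusion.} With the full partition we have shown $|\theta\partial_\theta\Psi|\lesssim d^C\theta^{1/4}P$. With the short one we have the same bound without $d^C$. Taking $C_*=8C$, we get $|\theta\partial_\theta\Psi|\lesssim\theta^{1/8}P$ for all $\theta$. We use this for $\theta\le\theta_0$. For $\theta\ge\theta_0\ge1/d$ we use \eqref{eq:step1}, and \eqref{eq:step2} with $\eta=\varepsilon^{2/5}$. This gives
\[
|\Psi(1,\varepsilon)-\Psi(1,0+)|\lesssim\bigl(\theta_0^{1/8}+\theta_0^{-1}(\varepsilon^{1/5}+d^{-1/8})\bigr)P ,
\]
and it remains to optimize over $\theta_0$.
\end{proof}

\subsection{Dilations}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
Let $\theta=1$, allow any $\varepsilon>0$, and replace $p$ by $p/r$ in all symbols. The map $\mathcal LA\coloneqq r\partial_rA+\sum_ip_i\,\partial_{e_i}A$ annihilates all these symbols and all functions of $x$. It satisfies
\[
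\mathcal L(AA')=(\mathcal LA)A'+A\,\mathcal LA'+\sum_i[p_i,A]\,\partial_{e_i}A' .
\]
Consequently $\mathcal LL=-\ii\sum_ib^*(\nabla_iV)\partial_{e_i}b$. The trace of $\partial_{e_i}(p_i(G-G_\infty))$ vanishes, so
\[
(r\partial_r-d)\Tr(G-G_\infty)=\Tr\mathcal LG=-\Tr G(\mathcal LL)G+\sum_i\Tr G[p_i,L]G(\partial_{e_i}L)G .
\]
By \eqref{eq:b}, $\sum_i(|\partial_{e_i}b|^2+|\partial_{e_i}h|^2)\lesssim d$. Hence $\mathcal LL$ has trace norm $\lesssim\sqrt d\,P$. Splitting each $\nabla_if$ as $(\nabla_if/|\nabla f|^{1/2})|\nabla f|^{1/2}$, we can write $[p_i,L]=J_i^*J$ with $\sum_i\hs{J_i}^2+\hs J^2\lesssim P$. Moreover, $\norm G\le1/\varepsilon$ and $\norm{BG}+\norm{GB^*}\lesssim\varepsilon^{-1/2}$, so that
\[
\sum_i\hs{JG(\partial_{e_i}L)G}^2\lesssim d\,(\varepsilon^{-4}+\varepsilon^{-3})P .
\]
By Cauchy--Schwarz, $|(r\partial_r-d)\Tr(G-G_\infty)|\lesssim\sqrt d\,(\varepsilon^{-3}+\varepsilon^{-2})P$.

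Now $\partial_\varepsilon\log\det(LG_\infty)=-\ii\Tr(G-G_\infty)$. We integrate from $\varepsilon\le1$ to infinity, and then over $\log r$, which ranges over an interval of length at most $2R/d$. It follows that $r^{-d}\log\det(LG_\infty)$ varies by $\lesssim d^{-1/2}\varepsilon^{-2}P$. The volume term in $\Psi$ is exactly proportional to $r^d$. The theorem thus follows from Proposition~\ref{prop:damping} with $\varepsilon=d^{-1/8}$.
\end{proof}

\section{Removing rough potentials}\label{sec:rough}

In this section we prove Theorem~\ref{thm:rough}. We take $\theta=1$, estimate uniformly in $\varepsilon$, and assume without loss of generality that $\Lambda\ge d$. Then $\norm B\lesssim1$.

\subsection{A bilinear estimate}

\begin{proposition}[Transversal scattering]\label{prop:bilinear}
Let $\varphi,\varphi'$ be a pair from Lemma~\ref{lem:whitney}, and let $\Lambda\ge(d^Nk_\iota)^C$. Let $A=J_1^*J_2$, where for $i=1,2$ and all $e$ and $u$
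\[
\norm{J_iu}\lesssim\norm{Bu},\qquad\norm{\partial_eJ_i}\lesssim1,\qquad\norm{J_i}_*^2\lesssim P .
\]
If $\hs A^2\lesssim\xi P$ with $\xi\le1$, then $|\Tr\varphi'A\varphi\,G|\lesssim\xi^{1/10}P$.
\end{proposition}

\begin{proof}
Let $Z,Z'$ be the supports of $\varphi,\varphi'$. Call an operator $A'$ \emph{dominated} if for all $e,u,u'$
\[
|\inner{u,A'u'}|\lesssim\norm{Bu}\norm{Bu'},\qquad|\inner{u,(\partial_eA')u'}|\lesssim\norm u\norm{Bu'}+\norm{Bu}\norm{u'} .
\]
We claim that for dominated $A'$ and $0<\eta\le1$,
\begin{equation}\label{eq:two}
|\Tr AG^ZA'G^{Z'}|+|\Tr AG^ZA'(G^{Z'})^*|\lesssim\eta^{1/2}P+\eta^{-2}\hs A\hs{A'} .
\end{equation}
For the first trace, let $G_\eta$ and $G'_\eta$ be the one-sided resolvents for $(Z,e_+)$ and $(Z',e_+)$. For the second, let $G_\eta$ belong to $(Z,e_-)$, and let $G'_\eta$ be the adjoint of the one-sided resolvent for $(Z',-e_-)$. In each case both families satisfy \eqref{eq:mourre} with the \emph{same} $\cD$; for an adjoint we keep the norm $\norm\cdot_{G'_\eta}$ of the original resolvent. By \eqref{eq:absorb},
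\[
\norm{A'G'_\eta u}_{G_\eta}\lesssim\norm u_{G'_\eta},\qquad\norm{A'^*G_\eta^*u}_{G'_\eta}\lesssim\norm u_{G_\eta}.
\]
Together with \eqref{eq:mourre} and \eqref{eq:apriori}, this shows that each of the five terms of $\Tr\cD(J_2G_\eta A'G'_\eta J_1^*)$ is $\lesssim\eta^{-1/2}P$. We integrate from $0$ to $\eta$ and use $\norm{G_\eta}+\norm{G'_\eta}\lesssim1/\eta$ at the endpoint. This proves \eqref{eq:two}.

The operator $A^*$ is dominated. Expanding the imaginary parts and taking $\eta=\xi^{2/5}$, we obtain
\begin{equation}\label{eq:golden}
\hs{BG^{Z'}AG^ZB^*}^2\lesssim\Tr A(\im G^Z)A^*(\im G^{Z'})\lesssim\xi^{1/5}P .
\end{equation}
Since $\varphi\varphi'=0$, the two identities \eqref{eq:parametrix} give
\[
\varphi G\varphi'=G^Z\bigl(A'-[L,\varphi](G-G_\infty)[L,\varphi']\bigr)G^{Z'},\qquad A'\coloneqq[L,\varphi]\varphi'-[L,\varphi]G_\infty[L,\varphi'] .
\]
By \eqref{eq:dom}, $A'$ is dominated, and $\hs{A'}^2\lesssim P$ by \eqref{eq:HS}. Its contribution is thus $\lesssim\xi^{1/10}P$, by \eqref{eq:two} with $\eta=\xi^{1/5}$. For the other term, \eqref{eq:XY}, \eqref{eq:crude} and \eqref{eq:X} give $\hs{B(G-G_\infty)B^*}^2\lesssim P$. We conclude with \eqref{eq:comm}, \eqref{eq:golden} and Cauchy--Schwarz.
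\end{proof}

\subsection{Summation over scattering angles}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
Part (a) is \eqref{eq:crude}, applied to the factors $|f|^{1/2}b$.

For (b), it suffices to consider $a_1(\Delta^Nf)a_2$ with $a_1,a_2\in\{a,as\}$. Up to sign, its kernel in momentum space is that of $a_1fa_2$, multiplied by
\[
|p-p'|^{2N}=\sum_{l=0}^N\binom Nl(|p|-|p'|)^{2(N-l)}\bigl(4|p||p'|\mathsf t\bigr)^l,\qquad\mathsf t\coloneqq\frac{1-\hat p\cdot\hat p'}2\in[0,1].
\]
Note that $\mathsf t^j$ is the scalar product of the $j$th tensor powers of $2^{-1/2}(1,\hat p)$ and $2^{-1/2}(1,-\hat p')$. We expand $(|p|-|p'|)^{2(N-l)}$ in powers of $|p|-\sqrt{d/2}$ and $|p'|-\sqrt{d/2}$. Each term then becomes a product of two operators of the form $|f|^{1/2}k(p)$, up to the sign of $f$. Since $||p|-\sqrt{d/2}|\le|s|/\sqrt{d/2}$, estimate \eqref{eq:crude} shows that the terms with $l\le2n+2$ contribute $\lesssim d^{C-N}P$.

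For $l\ge2n+3$ we use $|p\wedge p'|^2=4|p|^2|p'|^2\mathsf t(1-\mathsf t)$. It gives, for $\mathsf t<1$,
\[
(|p||p'|\mathsf t)^l=4^{-n}|p\wedge p'|^{2n}\,(|p||p'|)^{l-2n}\sum_{j\ge0}\binom{j+n-1}j\mathsf t^{\,j+l-n}.
\]
Next we insert Lemma~\ref{lem:whitney}. We arrive at a series of operators $\varphi'_\iota A_j\varphi_\iota$ with coefficients bounded by $d^{CN}k_\iota^{-2n}(1+j)^n$. Here $A_j=J_1^*J_2$, and each factor is $|f|^{1/2}a_i$ times one of the functions \eqref{eq:letters}, up to signs. The series converges in Hilbert--Schmidt norm, summing first over $\iota$. This suffices to sum the traces, because all kernels vanish on the diagonal, so that $G$ may be replaced by $G-G_\infty$.

It remains to estimate $\hs{A_j}$. By \eqref{eq:HS} and \eqref{eq:lens}, $\hs{A_j}^2\lesssim d^{CN}\xi P$. To gain decay in $j$, let $q=p'-p$. The vector $-q$ lies in the cone spanned by $p$ and $-p'$, and therefore $\mathsf t\le(1-\hat p\cdot\hat q)/2$. On each sphere the latter has a beta distribution, whose moment of order $2j$ is
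\[
\prod_{i=0}^{2j-1}\frac{(d-1)/2+i}{d-1+i}\le\prod_{i=0}^{2j-1}\frac{K+i}{2K+i}\le C_K(1+j)^{-K}\qquad\text{if }d\ge2K+1 .
\]
Hence $\hs{A_j}^2\lesssim d^{CN}\xi^{1/2}(1+j)^{-K/2}P$ for any fixed $K$ and large $d$.

By \eqref{eq:dom}, Proposition~\ref{prop:bilinear} applies with $\Lambda$ replaced by $\Lambda(d^Nk_\iota(1+j))^C$. The whole series is therefore
\[
\lesssim d^{CN}\xi^{1/20}P\sum_\iota k_\iota^{C-2n}\sum_{j\ge0}(1+j)^{C+n-K/20},
\]
where $C$ is independent of $n$ and $K$. We now fix $n$, and then $K$, so large that the first sum is at most $d^{CN}$ and the second converges.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

In this section we construct the trial functions. Let $\chi=\1_\Omega$, $\rho=\ee^\Delta\chi$ and $P=\nu P_1(\Omega)$. Then $\norm{\chi-\rho}_1=2P$, $\norm{\chi(1-\rho)}_1=P$, and $\cE(\chi)$ is comparable to $P$. We must show that $N_\Omega(d/2)\ge\norm\chi_1+c_0P$.

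We use two small constants, $\delta$ and $\kappa=\kappa(\delta)$, which are independent of $d$ and $\Omega$, and we put $D\coloneqq d^\kappa$. Constants $C_\delta,c_\delta$ may depend on $\delta$ but not on $\kappa$. The symbol $o(1)$ refers to $d\to\infty$, uniformly in $\Omega$.

\subsection{The dense and the sparse part}

The function $\mathfrak d=\sqrt{\log(1/\rho)}$ satisfies $|\nabla\mathfrak d|\le\frac12$. This is Hamilton's estimate \cite{Ham93}. Here it follows from the fact that a centred Gaussian variable of variance $\frac12$, conditioned on an event of probability $\rho$, has mean at most $\sqrt{\log(1/\rho)}$. Since $\int_{\{\mathfrak d\ge1\}}\chi\le2P$, there is $y_0\in[1/\delta,6/\delta]$ such that
\begin{equation}\label{eq:buffer}
\int_{\{y_0\le\mathfrak d<y_0+2\}}\chi\le\delta P .
\end{equation}
Let $\phi_1=\min(1,(y_0+1-\mathfrak d)_+)$ and $\phi_2=\min(1,(\mathfrak d-y_0-1)_+)$, so that $\phi_1\phi_2=0$. For band-limited $u\in L^2(\R^d)$,
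\[
\int_\Omega\Bigl(|\nabla(\phi_iu)|^2-\frac d2|\phi_iu|^2\Bigr)=\inner{u,Q[w_i,U_i]u},
\]
where, in the sense of distributions,
\[
w_i=\chi\phi_i^2,\qquad U_i=\tfrac12\Delta w_i-\operatorname{div}(\chi\phi_i\nabla\phi_i)+\chi|\nabla\phi_i|^2 .
\]
Let $N_i$ be the maximal dimension of a space of band-limited functions on which this form is negative definite. Then $N_\Omega(d/2)\ge N_1+N_2$.

\begin{lemma}[The sparse part]\label{lem:sparse}
$N_2\ge\frac32\norm{w_2}_1-C\delta P$.
\end{lemma}

\begin{proof}
The operator $A=-\Pi Q[w_2,U_2]\Pi$ is trace class. Since $\int s_-\dd\varpi=d/(d+2)$, we have $\Tr A\ge\frac34\norm{w_2}_1-\delta P$. By \eqref{eq:HS}, \eqref{eq:lens}, \eqref{eq:buffer} and H\"older's inequality,
\[
\hs A^2\le C\int\ee^{-|q|^2/16}\dd\mu_{w_2}+C\delta P\le C\norm{w_2}_2^{15/8}\inner{w_2,\rho}^{1/16}+C\delta P\le C\delta P .
\]
In the last step we used $\norm{w_2}_1\le2P$ and $\rho\le\ee^{-y_0^2}$ on $\supp w_2$. Finally, $N_2\ge2\Tr A-\hs A^2$, because $\1_{\{t>0\}}\ge2t-t^2$.
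\end{proof}

From now on we write $w=w_1$ and $U=U_1$.

\subsection{The scaling law for the counting function}

The next lemma, proved in Appendix~\ref{sec:app}, separates the regular part of a potential from the part covered by Theorem~\ref{thm:rough}.

\begin{lemma}[Regular and rough parts]\label{lem:decomp}
Let $K\ge1$ and $T=d/D$. There is $n_0=n_0(\kappa,K)$ such that the following holds for large $d$. Let $f=f_a+\operatorname{div}f_b+\Delta f_c$ be real, where $f_a,f_b,f_c$ are bounded by $C$ and have $L^1$ norm at most $CP$. Then there are real functions $f',f'',f'''$ such that $f^\flat\coloneqq f'+f''+(T\Delta)^Nf'''$ and $f$ have the same Fourier transform on $\{|q|\le2\sqrt d\}$, and
\begin{enumerate}[label=(\roman*)]
\item $\norm{f'}_\infty\le D^2$ and $\norm{f'}_1+\norm{\nabla f'}_1\le D^2P$;
\item $f^\flat,f'',f'''$ are bounded by $d^C$ and have $L^1$ norm at most $d^CP$;
\item $\norm{f''}_1+\norm{\ee^{\Delta/8}f'''}_2^2\le d^{-K}P$;
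\item $\norm{f-f'}_{H^{-n_0}}\le\sqrt P/d$, and $|\inner{f-f',u}|\le d^{-1}(P\norm u_\infty+\sqrt P\norm{\nabla u}_{H^{n_0}})$ for all bounded $u\in H^{n_0+1}$.
\end{enumerate}
\end{lemma}

The function $\bar\chi=\min(1,(3\rho-1)_+)$ satisfies $|\nabla\bar\chi|\le C$ and $\norm{\bar\chi-w}_1+\norm{\nabla\bar\chi}_1\le CP$. So the lemma applies to $w-\bar\chi$, and also to $U$, because $\Delta w=\Delta(w-\bar\chi)+\operatorname{div}\nabla\bar\chi$. Set
\[
w'\coloneqq\bar\chi+(w-\bar\chi)',\qquad m'\coloneqq1-\bar\chi+|w'-\bar\chi|+|U'| ,
\]
and, with a large absolute constant $C_1$,
\[
m\coloneqq m'+d^{-C_1}\bigl(|w-w'|+|U^\flat-U'|+|(w-\bar\chi)'''|+|U'''|\bigr).
\]
Since $\sum_j\norm{\nabla_jf}_1\le\sqrt d\,\norm{\nabla f}_1$, we may relabel the coordinates so that $\norm{\nabla_jf}_1\le CD^2P/\sqrt d$ for $f\in\{w',U',m'\}$ and $j\le M$.

Let $R=C_\delta\log D$ and $z_0=D^{-C_\delta}$. The two constants are fixed, in this order, in the proof of Proposition~\ref{prop:average}. For real $z>0$, the operator \eqref{eq:H} is self-adjoint and has a finite number $n_-(H)$ of negative eigenvalues. We fix a smooth probability density supported in $(1,2)$, and write $\overline n_r(w,U,m)$ for the average of $n_-(H_r)$ when $z/z_0$ has this density. Since $H\ge aQ[w,U]a$ and $aU^\flat a=aUa$,
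\begin{equation}\label{eq:N1}
N_1\ge\overline n_1(w,U^\flat,m).
\end{equation}

\begin{proposition}[Scaling of the count]\label{prop:count}
If $\kappa$ is small enough, and $N$ and $K$ are then chosen large enough, we have uniformly in $r$
\[
|r^{-d}\,\overline n_r(w,U',m)-\overline n_1(w,U^\flat,m)|=o(1)P .
\]
\end{proposition}

\begin{proof}
Let $|z|\le1$, $\re z>0$ and $y=-\im z>0$. Along the segment from $(w',U',m)$ to $(w',U',m')$, the data are $(d/y)$-admissible. By Theorem~\ref{thm:rough}(a), $\Phi_r$ changes by at most $y^{-C}P/d$ if $C_1$ is large enough. This fixes $C_1$.

Along the segments from $(w,U^\flat,m)$ and from $(w,U',m)$ to $(w',U',m)$, the data are $(d^C/y)$-admissible. By Theorem~\ref{thm:rough} and Lemma~\ref{lem:decomp}, $\Phi_r$ changes by at most
\[
(d/y)^C\bigl(d^{-K}+D^{-N}+d^{CN-K/20}\bigr)P\le y^{-C}P/d ,
\]
if we choose first $N$ and then $K$ large. Theorem~\ref{thm:scaling} applies to $(w',U',m')$ with $\Lambda=D^{C_\delta}/y$. Therefore
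\begin{equation}\label{eq:Phi}
|r^{-d}\Phi_r(w,U',m;z)-\Phi_1(w,U^\flat,m;z)|\le y^{-C}D^{C_\delta}d^{-c}P .
\end{equation}

The determinant $\ee^\Phi$ is holomorphic in $\re z>0$ and has only real zeros. Thus $-\pi^{-1}\im\Phi$ is harmonic in the lower quadrant and locally bounded up to the positive real axis. Away from the zeros, its boundary value is $n_-(H)$. This is Krein's formula, by which the phase of the perturbation determinant is $\pi$ times the spectral shift function \cite[Chapter~8]{Yaf92}.

Choose a smooth function $u$, supported in $\{|z-\frac32z_0|\le z_0\}$, that vanishes on the real axis, has the averaging density as its normal derivative there, and for which $\Delta u$ vanishes there to infinite order. We obtain it by scaling from the case $z_0=1$. By Green's formula, $\overline n_r$ is, up to sign, the integral of $\pi^{-1}\im\Phi_r\,\Delta u$ over the lower half-plane. So \eqref{eq:Phi} bounds the difference in the proposition by $Cz_0^{-C}D^{C_\delta}d^{-c}P$. This is $o(1)P$ for small $\kappa$.
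\end{proof}

\subsection{An averaged lower bound}

Let $\mathcal B_q=\{p:s(p)<0,\ s(p-q)<0\}$, and define the radial functions
\[
S_0(q)\coloneqq\varpi(\mathcal B_q),\qquad S(q)\coloneqq\int_{\mathcal B_q}\Bigl(\frac d2-p\cdot(p-q)\Bigr)\dd\varpi,\qquad\sigma\coloneqq S(0)-S .
\]
For $q=te_1$, symmetry gives $S=2\int_{\{s<0,\,p_1>t/2\}}(tp_1-s)\dd\varpi$. We differentiate in $t$ and integrate $2p_1=\partial_{e_1}s$ by parts. This shows that $\partial_tS$ equals $-t^2/2$ times the normalized area of the disc $\{s<0,\ p_1=t/2\}$. Hence $0\le\sigma\le1$. By \eqref{eq:lens}, $\sigma(q)\ge\frac12$ for $|q|\ge C$, and Lemma~\ref{lem:tails} yields
\begin{equation}\label{eq:surplus}
\int\sigma\dd\mu_\chi\ge cP .
\end{equation}

\begin{proposition}[Averaged inequality]\label{prop:average}
Let $r(t)^2=1-2t/d$ and $I=\int_0^Rr(t)^d\dd t$. Then
\[
\int_0^R\overline n_{r(t)}(w,U',m)\dd t\ge I\norm w_1+\frac12\int\sigma\dd\mu_w-\bigl(C\sqrt\delta+o(1)\bigr)P .
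\]
\end{proposition}

\begin{proof}
\emph{Step 1: Trial functions.} Let $\zeta=1-(1-\rho)^k$. Since $\rho\ge\ee^{-(y_0+1)^2}$ on $\supp\phi_1$, we can fix $k=k(\delta)$ such that on this set
\begin{equation}\label{eq:zeta}
1-\zeta\le\delta(1-\rho),\quad|\nabla\zeta|\le\delta(1-\rho)|\nabla\rho|,\quad|\Delta\zeta|\le\delta(1-\rho)(|\Delta\rho|+|\nabla\rho|).
\end{equation}
Moreover, $\norm{(1-\chi)\zeta}_1\le kP$. For $j\ge1$, Bessel's inequality for Hermite polynomials gives $\norm{\nabla^j\rho}_\infty^2\le j!$, and Plancherel's theorem gives $\norm{\nabla^j\rho}_2^2\le j!\,P$. Here tensors carry the Euclidean norm. By the Leibniz rule, $\zeta$ satisfies the same bounds with an extra factor $C_\delta^j$. So multiplication by $\zeta$ is bounded on $H^{n_0}$ uniformly in $d$, and $\int|q|^2\ee^{c_\delta|q|^2}\dd\mu_\zeta\le C_\delta P$.

Let $\mathcal I=\1_{\{s\le R\}}\zeta\Pi$ and $\mathcal R=\zeta\Pi-\mathcal I$. If $s(p)<0$, then $s(p+q)\le2p\cdot q+|q|^2$. Thus \eqref{eq:HS} gives
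\begin{equation}\label{eq:UV}
\hs{\inner s\mathcal R}^2\le C_\delta\ee^{-c_\delta R}P,\qquad\hs{\1_{\{s>R\}}w\zeta\inner s\Pi}^2+\hs{[s,\zeta]\Pi}^2\le C_\delta P .
\end{equation}
We fix the constant in the definition of $R$ so that $\ee^{-c_\delta R}+\ee^{-R/2}\le D^{-10}$.

\emph{Step 2: Reduction to a linear pencil.} We realize $H_r$ by replacing $p$ with $p/r$, where $r=r(t)$. Then $s$ becomes $(s+t)/r^2$, and $a=1$ on the range of $\mathcal I$. Therefore
\[
r^2\mathcal I^*H_r\mathcal I=\mathcal I^*\bigl(Q[w,r^2U']+tw\bigr)\mathcal I+r^2z\,J_t^*J_t,\qquad J_t\coloneqq\sqrt m\,b(p/r)\,\mathcal I .
\]
By \eqref{eq:b}, both $b(p/r)$ and its $t$-derivative belong to $\cS(1)$. We commute them with $\zeta$ and use $\norm{m\zeta^2}_1\le C_\delta D^2P$. Lemma~\ref{lem:legs} and \eqref{eq:UV} then give $\hs{J_t}^2+\hs{\partial_tJ_t}^2\le D^{C_\delta}P$. Since $J_t^*J_t\le2\int_0^R(|J_{t'}|^2+|\partial_{t'}J_{t'}|^2)\dd t'$, we can fix $z_0$ so that $zJ_t^*J_t$ is bounded by a single operator of trace $o(1)P$ for all $t\le R$ and $z\le2z_0$.

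Next, $r^2U'\le U'+2R|U'|/d$. By \eqref{eq:UV}, replacing $\mathcal I$ with $\zeta\Pi$ changes $\mathcal I^*Q[w,U']\mathcal I$ and $R\,\mathcal I^*w\mathcal I$ by $o(1)P$ in trace norm. By \eqref{eq:zeta}, the operators $\Pi\zeta w[s,\zeta]\Pi$ and $\Pi(1-\zeta^2)ws\Pi$ have trace norm at most $C\delta P$. We conclude that $r^2\mathcal I^*H_r\mathcal I\le\mathcal Q+t\mathcal M$ on the range of $\Pi$, where
\[
\mathcal Q\coloneqq\Pi Q[w,\zeta^2U']\Pi+E,\qquad\mathcal M\coloneqq\tfrac12\Pi(1+w)\Pi ,
\]
and $E\ge0$ is independent of $t$ and $z$, with $\Tr E\le(C\delta+o(1))P$. Setting $\mathcal A=\mathcal M^{-1/2}\mathcal Q\mathcal M^{-1/2}$, we obtain
\begin{equation}\label{eq:riesz}
\int_0^R\overline n_{r(t)}(w,U',m)\dd t\ge\Tr\mathcal A_--\Tr(\mathcal A+R)_- .
\end{equation}

\emph{Step 3: The lower bound.} The operator $\Theta=\frac12\Pi(3-w)\Pi$ satisfies $0\le\Theta\le\mathcal M^{-1}$, so $\Tr\mathcal A_-\ge-\Tr\Theta\mathcal Q$. Its density is $\rho_0=\frac32-\frac12S_0(p)w$. This function lies between $1$ and $\frac32$, and $\norm{\nabla^j\rho_0}_2^2\le C_jP$ for $j\ge1$ by \eqref{eq:lens}. Using Lemma~\ref{lem:decomp}(iv), and then \eqref{eq:buffer} and \eqref{eq:zeta}, we find
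\[
\inner{\zeta^2U',\rho_0}=\inner{U,\zeta^2\rho_0}+o(1)P\le\tfrac12\inner{\Delta w,\rho_0}+\bigl(C\sqrt\delta+o(1)\bigr)P .
\]
The kernel of $-Q[w,\frac12\Delta w]$ is that of $w$ multiplied by $d/2-p\cdot p'$. Hence
\[
-\Tr\Theta\,Q[w,\tfrac12\Delta w]=\tfrac32S(0)\norm w_1-\tfrac12\int S\dd\mu_w\ge S(0)\norm w_1+\tfrac12\int\sigma\dd\mu_w .
\]
Thus $\Tr\mathcal A_-\ge\norm w_1\int s_-\dd\varpi+\frac12\int\sigma\dd\mu_w-(C\sqrt\delta+o(1))P$.

\emph{Step 4: The upper bound.} Let $y=R-s_-$ and $A=\Pi\zeta^2U'\Pi$. By \eqref{eq:lens} and Lemma~\ref{lem:decomp}(iv), $\hs A^2\le C'P$, where $C'$ denotes constants independent of $d$. The operator $A_1=(1-w)^{1/2}s_-w\Pi$ also satisfies $\hs{A_1}^2\le C'P$, as one sees by commuting $s_-$ with $w$. For $u=\Pi u$, we insert $u=wu+(1-w)u$ in the first entry of $\inner{u,ywu}$ and obtain
\[
\inner{u,(\mathcal Q+R\mathcal M)u}\ge\inner{wu,y\,wu}+\tfrac R4\norm{(1-w)^{1/2}u}^2-\tfrac1R\norm{A_1u}^2+\inner{u,Au}.
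\]
Let $\Pi_1=\1_{\{s<-R/2\}}$, $u_1=\Pi_1wu$ and $u_2=u-u_1$. Since $y\ge R/2$ for $s\ge-R/2$,
\[
\tfrac R8\norm{u_2}^2\le\tfrac R4\norm{(1-w)^{1/2}u}^2+\inner{wu,y_+wu}.
\]
On the other hand,
\[
\inner{u,Au}\ge\inner{u_1,Au_1}-\tfrac R8\norm{u_2}^2-\tfrac2R\norm{A(u+u_1)}^2,
\]
and $\Pi_1A\Pi_1$ has trace norm at most $\ee^{-R/2}D^2P$. As $R\to\infty$, it follows that $\mathcal Q+R\mathcal M\ge-\Pi wy_-w\Pi-E'$, where $E'\ge0$ and $\Tr E'=o(1)P$. Finally, $w\Pi\mathcal M^{-1}\Pi w\le w$ and $\mathcal M\ge\frac12$, so that
\[
\Tr(\mathcal A+R)_-\le\norm w_1\int(s+R)_-\dd\varpi+o(1)P .
\]
Since $\int(s_--(s+R)_-)\dd\varpi=I$, the proposition follows from \eqref{eq:riesz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\frac12\le I\le1$. Hence \eqref{eq:N1} and Propositions~\ref{prop:count} and~\ref{prop:average} give
\[
N_1\ge\norm w_1+\frac12\int\sigma\dd\mu_w-\bigl(C\sqrt\delta+o(1)\bigr)P .
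\]
By \eqref{eq:buffer}, $\norm{w_2}_1\ge\norm{\chi-w}_1-\delta P$. Also $\int\sigma\dd\mu_\chi\le2\int\sigma\dd\mu_w+2\norm{\chi-w}_1$. Adding Lemma~\ref{lem:sparse}, we arrive at
\[
N_\Omega(d/2)\ge\norm\chi_1+\frac14\int\sigma\dd\mu_\chi-\bigl(C\sqrt\delta+o(1)\bigr)P .
\]
In view of \eqref{eq:surplus}, it remains to fix $\delta$ small and then to take $d$ large.
\end{proof}

\appendix
\section{Proofs of the decomposition lemmas}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:whitney}]
For a two-dimensional subspace $E$, let $\det_E(p,p')$ be the determinant of the projections of $p$ and $p'$ onto $E$. By invariance under rotations and under $SL_2(\R)$, the average of $\det_E^{2n}$ over all $E$ is a multiple of $|p\wedge p'|^{2n}$. By Jensen's inequality, the multiple is at least $d^{-2n}$. By Carath\'eodory's theorem, the average may be replaced by a convex combination of at most $d^{Cn}$ terms. It therefore suffices to expand $\det(y,y')^{2n}$ for $y,y'\in\R^2$ with $|y|,|y'|\le d$.

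On this set we use a Whitney partition of unity of $\{\det\ne0\}$. Its cubes have dyadic side lengths $\tau\le1$, and $|\det|$ is comparable to $C_2d^2\tau$ on their doubles, with $C_2$ large. There are at most $C(d/\tau)^4$ cubes of side $\tau$. We expand each localized piece of $\det^{2n}$ in a real Fourier series on the doubled cube, and multiply by a cut-off of product form. The coefficient of the frequency $\mathbf j\in\mathbb Z^4$ is at most $C_n(d^2\tau)^{2n}\inner{\mathbf j}^{-2n}$. This gives (i) and (ii) with $k_\iota=\inner{\mathbf j}/\tau$.

For (iii), let $(y_*,y_*')$ be the centre of the cube. Let $e_\pm$ be the normalization of the vector $\mathbf v$ that solves $\mathbf v\cdot y_*=1$ and $\mathbf v\cdot y_*'=\pm1$. Then $e_\pm\cdot y_*=\pm e_\pm\cdot y_*'\ge|\det(y_*,y_*')|/(4d)$, which is much larger than $\tau$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
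We use the following consequence of Stein's dimension-free bounds for symmetric diffusion semigroups \cite{Ste70} and for Riesz transforms \cite{Ste83}. For $1<\alpha<\infty$, the operators $\nabla\ee^{t\Delta}$ and $\ee^{t\Delta}\operatorname{div}$ have norm at most $C_\alpha t^{-1/2}$ on $L^\alpha$, with $C_\alpha$ independent of $d$. On $L^1$ and $L^\infty$, their norm is trivially at most $\sqrt{d/t}$. In this proof, $C'$ denotes constants independent of $d$.

Let $f^\flat=\mathsf k*f$, where $\widehat{\mathsf k}$ is the indicator function of the ball of radius $d^{3/2}+2\sqrt d$, averaged over translations in the ball of radius $d^{3/2}$. Then $\widehat{\mathsf k}=1$ for $|q|\le2\sqrt d$. By Cauchy--Schwarz, convolution with $\mathsf k$ has norm at most $(1+2/d)^{d/2}\le\ee$ on every $L^\alpha$. Bernstein's inequality gives (ii) for $f^\flat$.

With $t=D^{-1/10}$ and a large integer $j$, let $f_0=(1-(1-\ee^{t\Delta})^j)f^\flat$. Then
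\[
t\norm{f_0}_\alpha+t^{3/2}\norm{\nabla f_0}_\alpha\le C'P^{1/\alpha}\qquad(1<\alpha<\infty).
\]
Let $\tau=d^{-K'}$ with $K'$ large. Let $\vartheta$ be the odd piecewise linear function that vanishes on $[0,\tau]$, is the identity on $[2\tau,\sqrt D]$, and is constant beyond. Put $f_1=\vartheta(f_0)$. Taking $\alpha$ close to $1$ and using the inequalities of Chebyshev and H\"older, we get
\[
\norm{f_1}_1+\norm{\nabla f_1}_1\le C'\tau^{1-\alpha}t^{-3}P\le DP .
\]
Write $f_0-f_1=f_{\rm s}+f''$, where $|f_{\rm s}|\le\min(2\tau,|f_0|)$ and $f''$ is supported in $\{|f_0|>\sqrt D\}$. Taking $\alpha$ large gives $\norm{f''}_1\le C'D^{(1-\alpha)/2}t^{-\alpha}P\le\tau P$. Let
\[
f_2\coloneqq f^\flat-f_1-f''=f^\flat-f_0+f_{\rm s}.
\]
We have $\norm{f_{\rm s}}_2^2+\norm{f''}_2^2\le d^C\tau P$. If $j$ and then $n_0$ are large enough, Plancherel's theorem therefore gives
\begin{equation}\label{eq:small}
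\norm{f_2}_{H^{-n_0}}^2+\norm{f-f^\flat}_{H^{-n_0}}^2\le d^C\tau P .
\end{equation}
The first expression for $f_2$ shows that $\norm{\ee^{T\Delta/2}f_2}_1\le C'DP$, and the second that $\norm{\ee^{T\Delta/2}f_2}_\infty\le C'D$. Finally, set
\[
f'\coloneqq f_1+\bigl(1-(1-\ee^{T\Delta})^N\bigr)f_2,\qquad f'''\coloneqq\Bigl(-\int_0^1\ee^{uT\Delta}\dd u\Bigr)^Nf_2 .
\]
Then $(T\Delta)^Nf'''=(1-\ee^{T\Delta})^Nf_2$, which gives the decomposition of $f^\flat$ and properties (i) and (ii). For $K'$ large, (iii) and (iv) follow from \eqref{eq:small}. For the last bound in (iv) we also use that $1-\ee^{-T|q|^2}\le\sqrt T|q|$, and that $f-f^\flat$ has no frequencies with $|q|\le1$.
\end{proof}

\end{document}
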